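\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\rH}{\mathrm H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}

\title{Expectation thresholds for near-perfect packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every graph $H$ on at most $n$ vertices we determine, up to a power of $\log n$, how large $p$ must be for edge-disjoint copies of $H$ to cover almost all edges of $G_{n,p}$: the first moment bound is correct. The same holds for packing different graphs. This follows from a theorem on arbitrary set systems which joins the fractional Kahn--Kalai theorem to the R\"odl nibble. It has an asymptotically optimal main term, the logarithmic loss is only additive, and the sizes of the sets are unrestricted.
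\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a graph with at most $n$ vertices. Write $N(H,F)$ and $X_F$ for the numbers of copies of $F$ in $H$ and in $G_{n,p}$. A copy of $H$ in $G_{n,p}$ forces $X_F\ge N(H,F)$ for every $F\sub H$. The resulting lower bound on the threshold for $H$, the fractional expectation threshold, is correct up to a factor $O(\log e_H)$ \cite{FKNP,PP}. Dubroff \cite{Dub} showed that an unbounded factor can be lost even when $H$ is far from spanning. He traces such losses to coupon collector effects and points to the need for estimates finer than the general one.

A coupon collector who wants many complete sets pays the logarithm once, and afterwards wastes almost nothing. We show that this is a general fact about thresholds.

If $G_{n,p}$ contains $r$ edge-disjoint copies of $H$, then $X_F\ge rN(H,F)$. So each $F$ limits $r$ to about $\E_p[X_F]/N(H,F)$, and a single edge gives the trivial limit $p\binom n2/e_H$. Let
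\[
q^*(H)=\min\Big\{p\ge e_H\big/\tbinom n2:\ \frac{\E_p[X_F]}{N(H,F)}\ge\frac{p\binom n2}{e_H}\ \text{ for all }F\sub H\Big\}
\]
be the density at which the trivial limit becomes the strongest. By Markov's inequality, if $G_{n,p}$ contains at least $p\binom n2/(2e_H)$ edge-disjoint copies of $H$ with probability $1/2$, then $p\ge q^*(H)/4$. Our first result is a converse.

\begin{thm}\label{graphs}
There is a constant $C$ such that the following holds for $n\ge3$, $0<\eps\le1/2$ and any graphs $H_1,\dots,H_r$ with at most $n$ vertices each. If
\[
p\ge(\eps^{-1}\log n)^C\max_c q^*(H_c)\qquad\text{and}\qquad\sum_c e_{H_c}\le(1-\eps)p\tbinom n2,
\]
then $G_{n,p}$ contains edge-disjoint copies of $H_1,\dots,H_r$ with probability $1-O(n^{-2})$.
\end{thm}

The parameter $q^*$ is easy to estimate. If $H$ has maximum degree at most $\Delta$, and $s\ge1$ satisfies $e_F-1\le s(v_F-2)$ for all $F\sub H$, then for large $n$
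\begin{equation}\label{qbound}
q^*(H)\le(9\Delta/n)^{1/s}.
\end{equation}
One may take $s=(\Delta+2)/2$ in general and $s=d$ for $d$-degenerate graphs. So, for fixed $\eps$:
\begin{itemize}[leftmargin=2em]
\item Graphs of bounded degree $\Delta$, spanning or not, pack almost perfectly in $G_{n,p}$ once $p\ge n^{-2/(\Delta+2)}\log^{O(1)}n$. The exponent is optimal, as $K_{\Delta+1}$ shows. Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} proved this for constant $p$.
\item Spanning trees pack almost perfectly when their degrees are at most $np/\log^{O(1)}n$. Ferber and Samotij \cite{FS} required degrees at most $(np)^{1/6}/\log^6n$.
\item In $K_n$ itself the degrees of arbitrary graphs may grow like $c\log n/\log\log n$. So may the degeneracy, if the degrees are at most $n^{0.99}$. Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP} treated bounded degeneracy, with the better degree bound $cn/\log n$.
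\end{itemize}
(The results of \cite{KKOT,ABHP} also allow dense quasirandom hosts, which ours does not.)

Theorem~\ref{graphs} has little to do with graphs. Let $V$ be a set of size $N\ge3$, and let $V_p$ contain each element independently with probability $p$. For $\alpha\le q$, call a random set $S\sub V$ \emph{$(\alpha,q)$-spread} if
\[
\pr(U\sub S)\le\alpha q^{|U|-1}\qquad\text{for every nonempty }U\sub V.
\]
For $\alpha=q$ this is the usual notion of spread, but in applications $\alpha$ is typically far smaller than $q$.

\begin{thm}\label{main}
There is a constant $C$ such that the following holds for $0<\eps\le1/2$. Let $\cF_1,\dots,\cF_r$ be families of subsets of $V$, where $\cF_c$ supports an $(\alpha_c,q)$-spread random set. If
\[
(1+\eps)\sum_c\alpha_c+q\,(\eps^{-1}\log N)^C\le p\le1,
\]
then with probability at least $1-1/N$ the set $V_p$ contains pairwise disjoint sets $S_1\in\cF_1,\dots,S_r\in\cF_r$.
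\end{thm}

The case $r=1$ is the theorem of \cite{FKNP} with a worse logarithm. Taking $\alpha_c=q/r$ shows that, for every $H$ and every $r$, the first moment bound for $r$ edge-disjoint copies of $H$ is correct up to a factor $\log^{O(1)}n$. Taking $p=1$ gives a nibble theorem for all uniformities at once.

\begin{cor}\label{nibble}
There is a constant $c>0$ with the following property. Let $k\ge2$, and consider a $k$-uniform, $d$-regular hypergraph on $N$ vertices in which, for every $j$, any $j$ vertices lie in at most $q^{j-1}d$ edges. Then some matching misses only an $O(q^c\log N)$ fraction of the vertices.
\end{cor}

For fixed $k$, near-perfect matchings are supplied by the theorem of Frankl, R\"odl and Pippenger (see \cite{Kahn}), and the effect of the whole codegree sequence is studied in \cite{Vu,GK}. For growing $k$, the result of Alon, Bollob\'as, Kim and Vu \cite{ABKV} needs the ratio of codegree to degree to be exponentially small in $k$. In Corollary~\ref{nibble} a polylogarithmic $1/q$ suffices even when $k$ is a power of $N$.

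The proof keeps a small random reservoir. We take a member of $\cF_c$ out of it and then refill it so that it is exactly random again, at an average cost of $(1+\eps)\alpha_c$ per element. The logarithms are all spent on the reservoir, which is reused. As in \cite{ALWZ,FKNP}, the member is found in rounds, each leaving a smaller spread fragment. The other borrowed ideas are the planted second moment of \cite{MNSZ}, random pinning \cite{Mon,RT} and global hypercontractivity \cite{KLLM,KLM}.

We have not tried to optimize $C$. Perfect matchings show that it must be at least $1$ in Theorem~\ref{main}. The problem in \cite{Dub} of describing when the logarithm is needed for a \emph{single} copy is not solved here.

\subsubsection*{Usage}
Subgraphs $F$ have at least one edge and no isolated vertices, and $v_F,e_F$ count vertices and edges. Logarithms are natural and implied constants are absolute. We write $\rH$ for entropy and $I$ for mutual information. For $t\ge0$ put $\bar t=1-e^{-t}$. For a vector $t\in[0,\infty)^V$, the random set $W(t)$ contains each $i$ independently with probability $\bar t_i$; a scalar stands for a constant vector. The union of independent copies of $W(t)$ and $W(t')$ is thus a copy of $W(t+t')$.

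\section{Reduction to a domination statement}

In proving Theorem~\ref{main} we may assume that no $\cF_c$ contains $\emptyset$. Then $\alpha_c\ge1/N$ and $r\le N$. By rescaling $\eps$ and increasing $C$, we may also assume that $\eps$ is small, and it is enough to obtain $1+O(\eps)$ in place of $1+\eps$. Put
\[
z=2\lceil10\eps^{-1}\log N\rceil,\qquad\eta=z^{-6}.
\]
All statements about $(\alpha,q)$-spread sets below assume
\begin{equation}\label{standing}
1/N\le\alpha\le q\le z^{-C_0},
\end{equation}
with $C_0$ a large constant. In particular $z$ is large and $N\ge z^{C_0}$. If $C$ is large enough, the hypothesis of Theorem~\ref{main} gives \eqref{standing} even with $2q$ in place of $q$.

\begin{lem}\label{dom}
Let $r\le N$, and let $S_1,\dots,S_r$ be random sets such that $S_c$ is $(\alpha_c,q)$-spread conditionally on $S_1,\dots,S_{c-1}$. For some $p=(1+O(\eps))\sum_c\alpha_c+qz^{O(1)}$, if $p\le 1$, there is a coupling with
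\[
\pr(S_1\cup\dots\cup S_r\not\sub V_p)\le2N^{-4}.
\]
\end{lem}

This is the main part of the work. To make the sets disjoint we also need to know that spread survives a sparse random deletion.

\begin{lem}\label{avoid}
Suppose $\cF$ supports an $(\alpha,q)$-spread random set, and let $h=z^{-2}$. With probability at least $1-N^{-3}$, the members of $\cF$ disjoint from $V_h$ support an $(e^{3\eps}\alpha,e^{3\eps}q)$-spread random set.
\end{lem}

Lemma~\ref{dom} is proved in Sections~\ref{secdom} and~\ref{secstep}, and Lemma~\ref{avoid} in Section~\ref{secmom}.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\sum\alpha_c\le h/4$. Choose $S_1,S_2,\dots$ in turn. If the members of $\cF_c$ avoiding $S_1\cup\dots\cup S_{c-1}$ support an $(e^{3\eps}\alpha_c,e^{3\eps}q)$-spread random set, let $S_c$ be such a set. Otherwise declare failure and put $S_c=\emptyset$.

Lemma~\ref{dom} gives $p'=(1+O(\eps))\sum\alpha_c+qz^{O(1)}\le h$ and a coupling in which $\bigcup S_c\sub V_{p'}\sub V_h$ with probability at least $1-2N^{-4}$. If this inclusion holds and the conclusion of Lemma~\ref{avoid} holds for every $\cF_c$, there was no failure. So $V_{p'}$ contains the required sets with probability at least $1-2N^{-4}-rN^{-3}$.

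In general, split the indices into $O(z^2)$ groups, each with $\sum\alpha_c\le h/4$. The corresponding densities $p'$ add up to $(1+O(\eps))\sum\alpha_c+qz^{O(1)}$. If $p$ is at least this sum, then $V_p$ contains disjoint random sets distributed as the various $V_{p'}$, and a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graphs} and of \eqref{qbound}]
Let $V=E(K_n)$, let $S$ be a uniformly random copy of $H$, and put $\alpha=e_H/\binom n2$. If $U$ is a copy of $F$, then $\pr(U\sub S)=N(H,F)/N(K_n,F)$. Hence $S$ is $(\alpha,q)$-spread exactly when $q\ge q^*(H)$, and Theorem~\ref{graphs} follows from Theorem~\ref{main} with $\eps/2$ for $\eps$.

For \eqref{qbound}, assume $9\Delta\le n$, and let $F\sub H$ have $v$ vertices and $c$ components. There are at most $(2e_H)^c\Delta^{v-2c}$ embeddings of $F$ in $H$, and at least $n(n-1)(n/3)^{v-2}$ in $K_n$. Since $2e_H\le n\Delta$ and $v\ge2c$, we get $\pr(U\sub S)\le\alpha(9\Delta/n)^{v-c-1}$. Applying the hypothesis on $s$ to each component gives $e_F-1\le s(v-c-1)$.
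\end{proof}

\begin{proof}[Proof of Corollary~\ref{nibble}]
Counting pairs through a vertex gives $k\le2qN$, so a uniformly random edge is $(k/N,2q)$-spread. Put $\eps=(2q)^{1/(C+1)}\log N$, which we may assume is at most $1/3$. Apply Theorem~\ref{main} with $p=1$ and $r=\lfloor(1-2\eps)N/k\rfloor$.
\end{proof}

\section{Domination}\label{secdom}

Set
\[
\omega=q\eta^{-6},\qquad\gamma=\eta^{12},\qquad J=\eta^{-13}.
\]
Let $S$ be $(\alpha,q)$-spread. A \emph{step} for $S$ is a coupling of $S$ with random sets $Z,Z^-,D,T$ and a random vector $\delta\in[0,q]^V$ which, with $Z^+=Z^-\cup D$, satisfies the following.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Each of $Z$ and $Z^+$ is distributed as $W(\omega)$, and $Z^+$ is independent of $S$.
\item\label{S2} $S\cup Z^-\sub Z\cup T$.
\item\label{S3} Given $(S,Z,Z^-,T,\delta)$, the set $D$ is distributed as $W(\delta)$.
\item\label{S4} $T$ is contained in a random set which is distributed as $S$ and independent of $Z$.
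\item\label{S5} $\pr(\E[\delta_i\mid Z]>e^2\alpha)\le e^{-z}$ for every $i$.
\end{enumerate}
Think of $Z$ as the reservoir, $T$ as the part of $S$ not yet found, $D$ as the refill and $\delta$ as its cost. The \emph{trivial} step has $T=S$, $\delta=0$, and $Z^-=Z$ independent of $S$. The next lemma, proved in Section~\ref{secstep}, says that we can find a $\gamma$-fraction of $S$ and pay only for that fraction.

\begin{lem}\label{step}
For every $R\sub V$ there is a step for $S$ with $\E\delta_i\le\gamma\pr(i\in S)\one_{i\in R}$ for all $i$ and
\[
\E|T\cap R|\le(1-\gamma)\E|S\cap R|+O(\gamma\sqrt\eta)\,\E|S|+\gamma N^{-7}.
\]
\end{lem}

A \emph{run} for $S$ chains $J$ steps as follows. Put $T_0=S$, and let $Z_0$ be an auxiliary random variable independent of $S$. By \ref{S4} and induction, $T_{j-1}$ is $(\alpha,q)$-spread given $Z_{<j}=(Z_0,\dots,Z_{j-1})$. Given $Z_{<j}$, take a step $(Z_j,Z_j^-,D_j,T_j,\delta_j)$ for the conditional law of $T_{j-1}$. Make it conditionally independent of all earlier variables given $(Z_{<j},T_{j-1})$. Properties \ref{S1}--\ref{S3} give:
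\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $Z_1,\dots,Z_J$ are independent copies of $W(\omega)$, independent of $Z_0$.
\item\label{R2} $Z_j^+$ is a copy of $W(\omega)$ independent of $S$, $Z_0$ and all variables of the steps before $j$.
\item\label{R3} $S\cup\bigcup_jZ_j^-\sub T_J\cup\bigcup_{j\ge1}Z_j$.
\item\label{R4} Given the other variables (apart from the $Z_j^+$), the $D_j$ are independent copies of $W(\delta_j)$.
\end{enumerate}

\begin{lem}\label{run}
There is a run for $S$ with $\E|T_J|\le N^{-5}$ and $\sum_j\E\delta_{j,i}\le(1+O(\eps))\alpha$ for every $i$.
\end{lem}

\begin{proof}
We can use $Z_0$ to choose at random among finitely many runs. By the minimax theorem it therefore suffices, given weights $w_i\ge0$ with sum $1$, to find a run with $\E|T_J|\le N^{-5}$ and $\sum_{i,j}w_i\E\delta_{j,i}\le(1+O(\eps))\alpha$.

Replace $w_i$ by $\max(w_i,\eps/N)$, rounded up to a power of $1+\eps$. Now $\sum w_i\le(1+\eps)^2$ and $w$ takes at most $z$ values. Let $k_j=\E|T_j|$. If $k_{j-1}\le N^{-5}$, let step $j$ be trivial. Otherwise choose a level set $R$ of $w$ with $x:=\E|T_{j-1}\cap R|\ge k_{j-1}/z$, and apply Lemma~\ref{step} with this $R$ for each value of $Z_{<j}$. Since $\sqrt\eta=z^{-3}$, averaging gives
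\[
\E|T_j\cap R|\le x-(1-\eps)\gamma x,\qquad\sum_iw_i\E\delta_{j,i}\le\gamma x\,w_R,
\]
where $w_R$ is the value of $w$ on $R$.

By \ref{S4}, no $\pr(i\in T_j)$ increases with $j$. So $k_j\le(1-\gamma/(2z))k_{j-1}$, whence $k_J\le N^{-5}$. Also, the weighted cost of step $j$ is at most $(1-\eps)^{-1}$ times the decrease in $\E\sum_{i\in T_j}w_i$. These decreases add up to at most $\alpha\sum w_i$.
\end{proof}

We will use a standard martingale bound. If $x_1,x_2,\dots\in[0,M]$ is a finite adapted sequence and $x_l'$ is the conditional mean of $x_l$ given the past, then
\begin{equation}\label{mart}
\pr\Big(\sum x_l>(1+\eps)\sum x_l'+Mz/\eps\Big)\le e^{-z}.
\end{equation}
(Use $e^{\eps x}\le1+\eps(1+\eps)x$ on $[0,1]$.)

\begin{proof}[Proof of Lemma~\ref{dom}]
Put $A=\sum\alpha_c$ and $a=J\omega/\eps$. Split $1,\dots,r$ into consecutive blocks, with $\sum\alpha_c$ at most $2a$ on each block and at least $a$ on all but the last.

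\emph{The construction.} At the start of each block, draw a fresh reservoir consisting of $J$ independent copies of $W(\omega)$. To treat index $c$, take the run from Lemma~\ref{run} for the conditional law of $S_c$ given $S_1,\dots,S_{c-1}$. Sample its $Z_0$, and let $Z_1,\dots,Z_J$ be the current reservoir. Sample its other variables, except the $D_j$, from their conditional law given $Z_0,\dots,Z_J$. Finally draw $D_j\sim W(\delta_j)$, as \ref{R4} permits, and make $Z_1^+,\dots,Z_J^+$ the new reservoir.

Condition on the earlier blocks and on $S_1,\dots,S_{c-1}$. By \ref{R1}, \ref{R2} and induction, the reservoir at index $c$ then has the right law, and hence so does the whole run. In particular $(S_1,\dots,S_r)$ has its given law.

Attach a Poisson process of rate $1$ on $[0,\infty)$ to each $i\in V$. Realize every draw $W(\delta)$, including the fresh reservoirs, by consuming the next interval of length $\delta_i$ and including $i$ if that interval contains a point. With probability at least $1-N^{-4}$ all the sets $T_J$ are empty, and then \ref{R3} shows that $\bigcup S_c$ lies in the union of the draws. It remains to show that, with probability at least $1-N^{-4}$, each $i$ consumes a total length of at most $t^*=(1+O(\eps))A+qz^{O(1)}$. For then all draws lie in the set of $i$ having a point in $[0,t^*]$, which is a copy of $W(t^*)$.

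\emph{Consumption.} Fix $i$. The fresh reservoirs use at most $(A/a+1)J\omega=\eps A+J\omega$. Let $x_{c,j}$ be the variable $\delta_{j,i}$ of run $c$, and let $x'_{c,j}$ be its conditional expectation, within that run, given $Z_0,\dots,Z_j$.

Fix $j$ as well. Let $\cG_c$ be generated by
\begin{itemize}[leftmargin=2em]
\item everything in the blocks before that of $c$;
\item $S$, $Z_0$ and the variables of steps $1,\dots,j$ of the earlier runs in the block of $c$;
\item $Z_0,\dots,Z_j$ of run $c$.
\end{itemize}
We claim that, given $\cG_c$, the sets $Z_{j+1},\dots,Z_J$ of run $c$ are independent copies of $W(\omega)$. This is clear at the start of a block. If it holds for $c$, then the law of run $c$ given $\cG_c$ is its own conditional law given $Z_0,\dots,Z_j$, and \ref{R2} gives the claim for $c+1$. Consequently $\E[x_{c,j}\mid\cG_c]=x'_{c,j}$. By \eqref{mart}, except with probability $e^{-z}$,
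\[
\sum_cx_{c,j}\le(1+\eps)\sum_cx'_{c,j}+qz/\eps.
\]

By \ref{S5}, $x'_{c,j}\le e^2\alpha_c$ except with probability $e^{-z}$. For each block, sum $\min(x'_{c,j},e^2\alpha_c)$ over all $j$ and all $c$ in the block. This sum is at most $2e^2Ja$. By Lemma~\ref{run}, its mean given the earlier blocks is at most $1+O(\eps)$ times the sum of the $\alpha_c$ in the block. So by \eqref{mart}, except with probability $e^{-z}$, these sums add up to at most $(1+O(\eps))A+2e^2Jaz/\eps$.

Over all $i,j,c$ we have excluded at most $3N^3$ events, each of probability at most $e^{-z}\le N^{-20}$. This gives the required $t^*$.
\end{proof}

\section{A single step}\label{secstep}

Here we prove Lemma~\ref{step}. Let $k=\E|S|$ and $\chi_i=\one_{i\in S}$. If $k\le N^{-7}$ the trivial step works, so assume otherwise. Put
\[
\tau=q\eta^{-5},\qquad s=\eta^3\tau,\qquad b=\eta^4\tau,
\]
so that $\omega=\tau/\eta$. By \eqref{standing} we have $\omega\le\eta$.

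We need two facts about entropy. First, if a random set $B$ has $\E|B|\le x$, where $N^{-9}\le x\le N$, then
\begin{equation}\label{ent1}
\rH(B)\le\sum_i\rH(\one_{i\in B})\le x\log(eN/x)\le zx.
\end{equation}
Second, let $\psi_i$ be indicator variables, let $\cG_i\sub\cG_i'$ be $\sigma$-fields, and let $c_i\in[0,1]$ be $\cG_i$-measurable. Then
\begin{equation}\label{ent2}
\E\sum_ic_i\big|\E[\psi_i\mid\cG_i']-\E[\psi_i\mid\cG_i]\big|\le2\Big(\E\sum_ic_i\psi_i\Big)^{1/2}\Big(\sum_i\big[\rH(\psi_i\mid\cG_i)-\rH(\psi_i\mid\cG_i')\big]\Big)^{1/2}.
\end{equation}
This follows from Cauchy--Schwarz and the following bound on the relative entropy of two Bernoulli laws:
\begin{equation}\label{kl}
\mathrm{kl}(x\|y)\ge\frac{(x-y)^2}{2\max(x,y)}.
\end{equation}

\subsection*{The refill}
We hide $S$ in a random set, and refill each $i$ at a rate given by the posterior probability that $i\in S$. A few revealed coordinates will make these posteriors stable.

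Let $i_1,i_2,\dots$ be independent uniform elements of $V$, and let $\Lambda_n=(i_l,\chi_{i_l})_{l\le n}$. With $Y_t=S\cup W(t)$, the second set being independent of everything else, define
\[
G(t,n)=\sum_i\rH(\chi_i\mid Y_t\sm\{i\},\Lambda_n),\qquad G'(t,n)=\sum_i\rH(\chi_i\mid Y_t,\Lambda_n).
\]
Both lie in $[0,zk]$ by \eqref{ent1}. The first increases with $t$ and the second decreases with $n$. Put $n_1=\lceil\eta^9N\rceil$. Averaging over the $\eta^{-3}$ values $t=\tau,\tau+s,\dots$ and the $\eta^{-3}$ values $n=0,n_1,\dots$, we find $t\in[\tau,2\tau-s]$ and $n\le2\eta^6N$ with
\begin{equation}\label{stable}
G(t+s,n)-G(t,n)\le\eta^2k,\qquad G'(t+s,n)-G'(t+s,n+n_1)\le\eta^2k.
\end{equation}

Fix these, and write $\Lambda=\Lambda_n$. Let $X_0\sim W(t)$ and $X_1\sim W(s)$ be independent of each other and of $(S,\Lambda)$. Put $X=X_0\cup X_1$, $Y=S\cup X$ and $\theta=\overline{t+s}$, and define
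\[
\phi_i=\E[\chi_i\mid(S\cup X_0)\sm\{i\},\Lambda],\qquad\phi_i'=\E[\chi_i\mid Y\sm\{i\},\Lambda],\qquad\pi_i=\E[\chi_i\mid Y,\Lambda].
\]
Finally let $d_i=\min(\phi_i,b)\one_{i\in R}$ and $d_i'=\min(\phi_i',b)\one_{i\in R}$. Note that $\E d_i,\E d_i'\le\pr(i\in S)\one_{i\in R}$, and that $(d_i,d_i')$ is independent of $(\one_{i\in X_0},\one_{i\in X_1})$.

\begin{claim}\label{overlap}
$\E\sum_i\pi_i^2=O(\eta^5k)$.
\end{claim}

\begin{proof}
The left side is $\E|S\cap S'|$, where $S'$ is a conditionally independent copy of $S$ given $(Y,\Lambda)$. Let $\nu$ be the law of $S$, and let $L$ be the density of the law of $Y$ with respect to that of $X$. Then $L(Y)\pr(S=B\mid Y)=\nu(B)\theta^{-|B|}\one_{B\sub Y}$. Consider
\[
\Xi=2^{|S\cap S'|}e^{-2q|S|/\theta}L(Y)\,\frac{\pr(S=B\mid Y)}{\pr(S=B\mid Y,\Lambda)}\bigg|_{B=S'}.
\]
Averaging first over $S'$ and then over $X$, and using $\pr(U\sub S)\le q^{|U|}$, gives
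\[
\E\Xi\le\E\Big[e^{-2q|S|/\theta}\sum_B\nu(B)(2/\theta)^{|S\cap B|}\Big]\le\E\big[e^{-2q|S|/\theta}(1+2q/\theta)^{|S|}\big]\le1.
\]
So $\E\log\Xi\le0$. Since $\E\log L(Y)\ge0$, this yields $(\log2)\E|S\cap S'|\le2qk/\theta+I(S;\Lambda\mid Y)$. Here $q/\theta\le2\eta^5$, and $I(S;\Lambda\mid Y)\le(n/N)zk\le2\eta^5k$.
\end{proof}

The next claim is the key point. An observer who sees $Y$ and a little extra information cannot tell $S$ from the set $X_1$ weighted by $d$.

\begin{claim}\label{compare}
Let $\xi$ be any random variable, jointly distributed with $(S,X_0,X_1,\Lambda)$, with $\rH(\xi)\le2z\gamma k$. Let $a_i\in[0,1]$ be functions of $(Y,\xi)$ which vanish for $i\notin R$. Then
\[
\E\sum_{i\in S}a_i\le\frac1{\bar s}\,\E\sum_{i\in X_1}d_ia_i+O(\eta k).
\]
\end{claim}

\begin{proof}
We pass from the left side to the right in four moves.

(i) Take the $i_l$ with $l>n$ independent of all other variables, including $\xi$. By the chain rule,
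\[
\rH(\xi)\ge\sum_{l=n}^{n+n_1-1}\frac1N\sum_iI(\chi_i;\xi\mid Y,\Lambda_l).
\]
So for one of these $l$ the inner sum is at most $N\rH(\xi)/n_1\le\eta^2k$. With \eqref{stable} this gives
\[
\sum_iI(\chi_i;\xi\mid Y,\Lambda)\le\sum_iI(\chi_i;\xi,\Lambda_l\mid Y,\Lambda)\le2\eta^2k.
\]
Now \eqref{ent2} yields $\E\sum_{i\in S}a_i\le\E\sum_ia_i\pi_i+O(\eta k)$.

(ii) By Bayes' rule, $\pi_i=\one_{i\in Y}\,\phi_i'/(\phi_i'+(1-\phi_i')\theta)$. Thus $\pi_i\le\one_{i\in Y}\phi_i'/\theta$. Moreover $\pi_i\ge\eta^4/3$ whenever $i\in Y$ and $\phi_i'>b$. So for $i\in R$,
\[
\pi_i\le\one_{i\in X}\,d_i'/\theta+\chi_ib/\theta+3\eta^{-4}\pi_i^2.
\]
By Claim~\ref{overlap}, $\E\sum_ia_i\pi_i\le\theta^{-1}\E\sum_{i\in X}d_i'a_i+O(\eta k)$.

(iii) Given $(S,X,\Lambda)$, the indicators $\psi_i=\one_{i\in X_1}$ are independent, with means $\one_{i\in X}\bar s/\theta$. Hence $\sum_iI(\psi_i;\xi\mid S,X,\Lambda)\le\rH(\xi)\le\eta^2k$. Apply \eqref{ent2} with $c_i=d_i'/\bar s\le1$, for which $\E\sum c_i\psi_i\le k$. This gives
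\[
\theta^{-1}\E\sum_{i\in X}d_i'a_i\le\bar s^{-1}\E\sum_{i\in X_1}d_i'a_i+O(\eta k).
\]

(iv) Replacing $d_i'$ by $d_i$ on the right changes it by at most $\E\sum_i|\phi_i-\phi_i'|$. The conditioning that defines $\phi_i$ can be enlarged to include $Y\sm\{i\}$ without changing $\phi_i$. So \eqref{ent2} and \eqref{stable} bound this error by $2\eta k$.
\end{proof}

\subsection*{Trading part of $S$ for the refill}
For $0\le u\le\gamma$, let $B_u$ be distributed as $W(ud)$ given $(S,X_0,X_1,\Lambda)$, and put $A_u=X\cup B_u$. For an increasing function $f:2^V\to(0,\infty)$ define
\[
\Phi_u(A)=\log\E_K\,f(A\cup(S\sm K)),\qquad\Psi(u)=\E\,\Phi_u(A_u).
\]
Here $\E_K$ averages, for fixed $S$, over a set $K$ that contains each element of $S\cap R$ independently with probability $u$.

\begin{claim}\label{deriv}
$\Psi'(u)\ge-O(\eta k)$ for $0<u<\gamma$.
\end{claim}

\begin{proof}
Given all the other variables, sample $K$ from the law just described, reweighted by $f(\hat Y)$, where $\hat Y=A_u\cup(S\sm K)$. Put
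\[
a_i=\one_{i\in R}\big(1-f(\hat Y\sm\{i\})/f(\hat Y)\big)\in[0,1].
\]
As $f$ is increasing, each element of $S$ lies in $K$ with conditional probability at most $u$. So $\E|K|\le\gamma k$, and also $\E|B_u|\le\gamma k$. By \eqref{ent1}, the pair $\xi=(B_u,K\sm A_u)$ has entropy at most $2z\gamma k$. Since $\hat Y=(Y\cup B_u)\sm(K\sm A_u)$, Claim~\ref{compare} applies to these $a_i$.

The derivative $\Psi'(u)$ has two parts. The change in the law of $K$ contributes
\[
-\frac1{1-u}\,\E\sum_{i\in S\sm(K\cup A_u)}a_i\ \ge\ -\E\sum_{i\in S}a_i-O(\eta k).
\]
The change in the law of $B_u$ contributes
\[
\E\sum_id_i\big[\Phi_u(A_u\cup\{i\})-\Phi_u(A_u)\big]=\frac1{e^s-1}\,\E\sum_{i\in X_1\sm(X_0\cup B_u)}d_i\big[\Phi_u(A_u)-\Phi_u(A_u\sm\{i\})\big],
\]
where the equality holds because $X_1$ is independent of $(S,d,X_0,B_u)$.

For $i\in R\sm S$, the inequality $\log x\ge1-1/x$ shows that the last bracket is at least the mean of $a_i$ over the reweighted $K$. For $i\in S$ the bracket is nonnegative. Also $e^s-1=e^s\bar s$ and $\E\sum_{i\in X_0\cup B_u\cup S}d_i\le(2\tau+2b)k$. So the second contribution is at least
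\[
\bar s^{-1}\,\E\sum_{i\in X_1}d_ia_i-O(\eta k),
\]
and Claim~\ref{compare} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{step}]
Let $\zeta=(\tilde S,\tilde\Lambda,\tilde X_0,\tilde X_1,\tilde B)$ be distributed as $(S,\Lambda,X_0,X_1,B_\gamma)$, and put $\tilde A=\tilde X_0\cup\tilde X_1\cup\tilde B$. Consider couplings of $Y$ with $\zeta$ in which $Y\sub\tilde A\cup\tilde S$; these clearly exist. Among them choose one minimizing $\E|T\cap R|$, where $T=Y\sm\tilde A$.

By linear programming duality, the minimum is the maximum over $F:2^V\to\mathbb R$ of $\E F(Y)-\E M_F$, where
\[
M_F=\max_{y\sub\tilde A\cup\tilde S}\big\{F(y)-|(y\sm\tilde A)\cap R|\big\}.
\]
Replacing $F(y)$ by $\max_{y'\sub y}F(y')$ does not change $M_F$, so we may take $F$ increasing. Let $\beta=\sqrt\eta$ and $f=e^{\beta F}$, and write $k_R=\E|S\cap R|$. For $K\sub\tilde S\cap R$ we have $F(\tilde A\cup(\tilde S\sm K))\le M_F+|(\tilde S\cap R)\sm K|$. Therefore
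\[
\Psi(\gamma)\le\beta\,\E M_F+k_R\log\big(\gamma+(1-\gamma)e^\beta\big)\le\beta\,\E M_F+\beta k_R\big(1-\gamma(1-\beta)\big).
\]
On the other hand $\Psi(\gamma)\ge\beta\,\E F(Y)-O(\gamma\eta k)$ by Claim~\ref{deriv}. Hence
\[
\E|T\cap R|\le(1-\gamma)k_R+O(\gamma\sqrt\eta\,k).
\]

Extend the coupling by sampling $(S,X)$ given $Y$. Let $\delta=\gamma\tilde d$, where $\tilde d$ is the vector $d$ computed from $\zeta$. Then $\delta_i\le\gamma b\le q$ and $\E\delta_i\le\gamma\pr(i\in S)\one_{i\in R}$. Given everything so far, take independent sets $Q\sim W(\omega-t-s-\delta)$ and $D\sim W(\delta)$, and put
\[
Z=\tilde A\cup Q,\qquad Z^-=X\cup Q.
\]
Properties \ref{S2} and \ref{S3} are immediate. Given $(S,X)$, the set $Q\cup D$ is a copy of $W(\omega-t-s)$. Given $(\tilde S,\tilde\Lambda,\tilde X_0)$, the set $\tilde X_1\cup\tilde B\cup Q$ is a copy of $W(\omega-t)$. These two facts give \ref{S1} and, as $T\sub\tilde S$, also \ref{S4}.

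It remains to check \ref{S5}. This is where we use the full strength of $(\alpha,q)$-spread. For $U\not\ni i$,
\[
\E[\phi_i\one_{U\sub X_0}]\le\E[\phi_i\one_{U\sub S\cup X_0}]=\pr(i\in S,\ U\sub S\cup X_0)\le\alpha(q+\bar t)^{|U|}\le\alpha(2\bar t)^{|U|}.
\]
Since $\phi_i$ is independent of $\one_{i\in X_0}$, the resulting bound also holds when $i\in U$. So $g=\alpha^{-1}\E[\delta_i\mid\tilde X_0]$ satisfies $0\le g\le N$ and $\E[g\one_{U\sub\tilde X_0}]\le(2\bar t)^{|U|}$ for all $U$.

Now $\delta$ is a function of $(\tilde S,\tilde\Lambda,\tilde X_0)$, and $Z$ is the union of $\tilde X_0$ with a copy of $W(\omega-t)$ independent of this triple. So $\E[\delta_i\mid Z]=\alpha\E[g\mid Z]$. Since $\bar t/\bar\omega\le4\eta$, Lemma~\ref{global} below, with $m=z$, gives $\|\E[g\mid Z]\|_z\le e$. Markov's inequality yields \ref{S5}.
\end{proof}

\section{Two moment bounds}\label{secmom}

The first bound is a form of global hypercontractivity. Its proof follows the replacement argument of \cite{KLLM}; see also the level-$d$ inequalities of \cite{KLM}.

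\begin{lem}\label{global}
Let $m\ge4$ be even, and let $0<\sigma\le\rho/(16m^4)$ with $\rho\le1$. Let $Z=V_\rho$, and let $X$ retain each element of $Z$ independently with probability $\sigma/\rho$. Suppose $0\le g\le e^m$ and $\E[g(X)\one_{U\sub X}]\le(2\sigma)^{|U|}$ for every $U\sub V$. Then $\|\E[g(X)\mid Z]\|_m\le e$.
\end{lem}

\begin{proof}
Any function on $2^V$ can be written as $f(x)=\sum_Uc_U\prod_{i\in U}(x_i-\sigma)$. Let $\partial_U$ denote the mixed partial derivative in the variables of $U$. Put $v=\sigma(1-\sigma)/(4m^2)$ and
\[
[f]_y^2=\sum_Uc_U^2y^{|U|},\qquad M(f)=\max_U4^{-|U|}[\partial_Uf]_v.
\]
Let the $\xi_i$ be independent centered Bernoulli$(\lambda)$ variables, and put $f_{\theta,\lambda}=\sum_Uc_U\prod_{i\in U}\theta\xi_i$. We claim that
\begin{equation}\label{hyp}
\|f_{\theta,\lambda}\|_m\le M(f)\qquad\text{whenever }\theta\le1/(4m)\text{ and }2m^2\lambda\theta^2\le v.
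\end{equation}

Let $\xi'$ be uniform on $\{\pm\sqrt{2\lambda}\}$. For real $x,y$, since $|\E\xi_i^j|\le\lambda$ for $j\ge2$,
\[
\E(x+y\xi_i)^m\le x^m+(e-2)\lambda\big(x^{m-2}(my)^2+(my)^m\big)\le\E(x+y\xi')^m+\lambda(my)^m.
\]
Apply this to each variable in turn. Then use Bonami's inequality \cite[Chapter~9]{OD}, which says that $\|\sum_Uy_U\prod_{i\in U}\sigma_i\|_m^2\le\sum_U(m-1)^{|U|}y_U^2$ for independent uniform signs $\sigma_i$. We obtain
\begin{align*}
\E f_{\theta,\lambda}^m&\le\sum_U\lambda^{|U|}\big((m\theta)^{|U|}[\partial_Uf]_{2m\lambda\theta^2}\big)^m\\
&\le M(f)^{m-2}\sum_U(m^2\lambda\theta^2)^{|U|}[\partial_Uf]^2_{2m\lambda\theta^2}=M(f)^{m-2}[f]^2_{(m^2+2m)\lambda\theta^2}\le M(f)^m,
\end{align*}
which proves \eqref{hyp}.

Now let $U$ attain the maximum in $M(g)$, and put $f=4^{-|U|}\partial_Ug$. Then $M(f)=[f]_v=M(g)$. For $U'\sub U$ the hypothesis gives $\E[g(X)\mid X\cap U=U']\le2^{|U|}$, so $\E|f(X)|\le1$. Also $|f|\le e^m$, and therefore $\|f(X)\|_{m/(m-1)}\le e$. Take $\lambda=\sigma$, $\xi_i=\one_{i\in X}-\sigma$ and $\theta=1/(4m^2)$. By H\"older's inequality and \eqref{hyp},
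\[
M(g)^2=[f]_v^2=\E[f(X)f_{\theta,\sigma}]\le e\,M(g).
\]
So $M(g)\le e$. Finally $\E[g(X)\mid Z]=g_{\sigma/\rho,\rho}$ with $\xi_i=\one_{i\in Z}-\rho$, and \eqref{hyp} applies again.
\end{proof}

The second bound says that two disjoint sparse random sets are nearly independent.

\begin{lem}\label{pair}
Let $h=z^{-2}$ and $z'=z/(z-1)$. Place each element of $V$ independently in $Z$ with probability $h$, in $Y$ with probability $h$, and otherwise in neither. Then $\|\E[f(Z)\mid Y]\|_z\le\|f(Z)\|_{z'}$ for every $f\ge0$.
\end{lem}

\begin{proof}
By duality we need $\E[f(Z)g(Y)]\le\|f\|_{z'}\|g\|_{z'}$ for $f,g\ge0$. Such an inequality extends to products by applying it one coordinate at a time, so assume $|V|=1$. Normalize so that $\E f=\E g=1$. Then $\E[f(Z)g(Y)]=1+h^2xy$, where $x=f(0)-f(1)$ and $y=g(1)-g(0)$. There is nothing to prove unless $xy>0$, and by symmetry we may assume $x,y>0$.

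Jensen's inequality gives $\log\|f\|_{z'}\ge z^{-1}\E[f\log f]=z^{-1}\mathrm{kl}(hf(1)\|h)$, and likewise for $g$. By \eqref{kl} for $f$ and Pinsker's inequality for $g$,
\[
\log(\|f\|_{z'}\|g\|_{z'})\ge z^{-1}(1-h)^2\big(hx^2/2+2h^2y^2\big)\ge z^{-1}h^{3/2}xy=h^2xy.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{avoid}]
Let $S\in\cF$ be $(\alpha,q)$-spread. By Lemma~\ref{dom} with $r=1$, we can couple it with $Z\sim V_h$ so that $\pr(S\not\sub Z)\le2N^{-4}$. Given $(S,Z)$, put each element of $V\sm Z$ in $Y$ independently with probability $h/(1-h)$. Then $Y\sim V_h$, and $(Y,Z)$ is as in Lemma~\ref{pair}.

For nonempty $U$ let $g_U=\pr(U\sub S\sub Z\mid Y)$. Call $U$ \emph{bad} if $g_U>\beta_U:=e^{\eps|U|}\alpha q^{|U|-1}$. Lemma~\ref{pair}, applied to $f=\pr(U\sub S\sub Z\mid Z)\le1$, gives $\E g_U^z\le\pr(U\sub S)^{z-1}$. Hence
\[
\E\sum_{U\text{ bad}}g_U\le\sum_{U\ne\emptyset}\beta_U^{1-z}\,\E g_U^z\le\sum_{U\ne\emptyset}e^{-\eps(z-1)|U|}\le N^{-4}.
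\]

Let $\mathcal E$ be the event that $S\sub Z$ and $S$ contains no bad set. It fails with probability at most $3N^{-4}$. So with probability at least $1-N^{-3}$ over $Y$ we have $\pr(\mathcal E\mid Y)\ge1-\eps$. For such a $Y$, condition on $\mathcal E$. Then $S$ avoids $Y$, and it contains each nonempty $U$ with probability at most $\beta_U/(1-\eps)\le e^{3\eps}\alpha(e^{3\eps}q)^{|U|-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHP} P.~Allen, J.~B\"ottcher, J.~Hladk\'y and D.~Piguet. Packing degenerate graphs. \emph{Adv. Math.} 354 (2019), 106739.

\bibitem{ABKV} N.~Alon, B.~Bollob\'as, J.~H. Kim and V.~H. Vu. Economical covers with geometric applications. \emph{Proc. London Math. Soc.} 86 (2003), 273--301.

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194 (2021), 795--815.

\bibitem{Dub} Q.~Dubroff. Thresholds vs.\ expectation thresholds for non-spanning graphs. arXiv:2602.00278.

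\bibitem{FS} A.~Ferber and W.~Samotij. Packing trees of unbounded degrees in random graphs. \emph{J. London Math. Soc.} 99 (2019), 653--677.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park. Thresholds versus fractional expectation-thresholds. \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{GK} S.~Gould and T.~Kelly. Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs. arXiv:2511.11375.

\bibitem{Kahn} J.~Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms} 8 (1996), 149--157.

\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long and D.~Minzer. Hypercontractivity for global functions and sharp thresholds. \emph{J. Amer. Math. Soc.} 37 (2024), 245--279.

\bibitem{KLM} N.~Keller, N.~Lifshitz and O.~Marcus. Sharp hypercontractivity for global functions. arXiv:2307.01356.

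\bibitem{KKOT} J.~Kim, D.~K\"uhn, D.~Osthus and M.~Tyomkyn. A blow-up lemma for approximate decompositions. \emph{Trans. Amer. Math. Soc.} 371 (2019), 4655--4742.

\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.} 19 (2008), 385--403.

\bibitem{MNSZ} E.~Mossel, J.~Niles-Weed, N.~Sun and I.~Zadik. A second moment proof of the spread lemma. arXiv:2209.11347.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PP} J.~Park and H.~T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.} 37 (2024), 235--243.

\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA 2012}, 373--387.

\bibitem{Vu} V.~H. Vu. New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help. \emph{Random Structures Algorithms} 17 (2000), 29--63.

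\end{thebibliography}

\end{document}
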